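\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\HFK}{\widehat{\mathit{HFK}}}
\newcommand{\HF}{\widehat{\mathit{HF}}}
\newcommand{\SFH}{\mathit{SFH}}
\newcommand{\CF}{\mathit{CF}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\s}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fT}{\mathfrak T}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\al}{\boldsymbol\alpha}
\newcommand{\be}{\boldsymbol\beta}
\newcommand{\wt}{\widetilde}
\newcommand{\spinc}{\mathrm{spin}^{\mathrm c}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\lk}{lk}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
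\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title[Knot Floer homology of cyclic branched covers]{Rank inequalities for the knot Floer homology of cyclic branched covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a nullhomologous knot in a closed three-manifold $Y$, with $n$--fold cyclic branched cover $\Sigma_n(K)$. For every prime $p$ we construct a spectral sequence over $\F_p$ from the knot Floer homology of $(\Sigma_p(K),K)$ to that of $(Y,K)$. It gives a rank inequality in each $\spinc$ structure and Alexander grading whenever $n$ is a power of $p$. The same inequality holds for the sutured Floer homology of any regular cover whose deck group is a $p$--group. Conversely, the homology of any finite complex with a $\Z/n$ action, together with that of its fixed set, is realized by a knot in $S^3$ and its lift. Hence the graded rank inequality holds over a field exactly when $n$ is a power of the characteristic, and torsion of every order occurs in $\HFK(S^3,K;\Z)$.
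\end{abstract}

\maketitle

\section{Introduction}

Knot Floer homology, due to Ozsv\'ath and Szab\'o~\cite{OSknot} and to Rasmussen~\cite{Ra}, assigns a finitely generated abelian group $\HFK(Y,K)$ to a nullhomologous knot $K$ in a closed oriented three-manifold $Y$. Fix a Seifert surface. The group then splits into summands $\HFK(Y,K,\s,i)$, indexed by a $\spinc$ structure and an Alexander grading.

The surface also determines cyclic branched covers $\pi\colon\Sigma_n(K)\to Y$. The branch set upstairs is a nullhomologous knot, for which we keep the name $K$. Its Floer homology was first computed in examples by Grigsby~\cite{Gr} and Levine~\cite{Le}. For $Y=S^3$, Hendricks~\cite{He} used the localization theorem of Seidel and Smith~\cite{SS} to construct a spectral sequence over $\F_2$ relating $\HFK(\Sigma_2(K),K)$ to $\HFK(S^3,K)$, and so proved a rank inequality conjectured by Levine. After partial results of Lipshitz and Treumann~\cite{LT}, Large~\cite{La} removed the restriction on $Y$. These theorems concern $n=2$. Bao, Lawson and Mak~\cite{BLM} have recently extended the Seidel--Smith theorem to odd primes, assuming a stable normal trivialization. They expect Hendricks' theorem to extend as well, but leave this open.

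We treat all primes and all $Y$. Let $\Lambda$ be the two-dimensional vector space over $\F_p(\!(q)\!)$ with basis $1,\theta$; this is the completed Tate cohomology of $\Z/p$.

\begin{theorem}\label{main}
Let $K\subset Y$ be a nullhomologous knot, $p$ a prime, $i$ an integer, and $\ft$ a $\spinc$ structure on $\Sigma_p(K)$ pulled back from $Y$. There is a spectral sequence with
\[
E^1=\HFK(\Sigma_p(K),K,\ft,i;\F_p)\otimes\Lambda,\qquad
E^\infty\cong\bigoplus_{\pi^*\s=\ft}\HFK(Y,K,\s,i;\F_p)\otimes\Lambda,
\]
the isomorphism being one of $\F_p(\!(q)\!)$--vector spaces.
\end{theorem}

\begin{corollary}\label{rank}
If $n$ is a power of the prime $p$, then for all $\ft$ and $i$,
\[
\dim\HFK(\Sigma_n(K),K,\ft,i;\F_p)\ \geq\sum_{\pi^*\s=\ft}\dim\HFK(Y,K,\s,i;\F_p).
\]
In particular $\dim\HFK(\Sigma_n(K),K;\F_p)\geq\dim\HFK(Y,K;\F_p)$.
\end{corollary}

If knot Floer homology were always torsion-free, Corollary~\ref{rank} would imply the same inequality for every $n$ and every field. Our second theorem shows that this extension is false, already in the three-sphere. Write $\s_0$ for the pullback of the unique $\spinc$ structure on $S^3$.

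\begin{theorem}\label{realize}
Let $n\geq1$, and let $G=\Z/n$ act simplicially on a finite simplicial complex $X$. There are a knot $K\subset S^3$ and an integer $i$ such that, up to shifts in grading,
\[
\HFK(\Sigma_n(K),K,\s_0,i;\Z)\cong\wt H_*(X;\Z),\qquad
\HFK(S^3,K,i;\Z)\cong\wt H_*(X^G;\Z).
\]
\end{theorem}

The two theorems together give the exact range of the graded inequality.

\begin{corollary}\label{iff}
Let $n\geq2$ and let $\Bbbk$ be a field. The inequality
\[
\dim\HFK(\Sigma_n(K),K,\s_0,i;\Bbbk)\geq\dim\HFK(S^3,K,i;\Bbbk)
\]
holds for all knots $K\subset S^3$ and all $i$ if and only if $n$ is a power of the characteristic of $\Bbbk$.
\end{corollary}

\begin{corollary}\label{torsion}
Every finitely generated abelian group is isomorphic to $\HFK(S^3,K,i;\Z)$ for some $K$ and $i$.
\end{corollary}

Jabuka and Mark~\cite{JM} found torsion in $\mathit{HF}^+$ of a surface times a circle, but we know of no earlier example of torsion in $\HFK(S^3,K;\Z)$. We do not decide whether the inequality of \emph{total} ranks can fail outside the range of Corollary~\ref{rank}.

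Theorem~\ref{main} is a case of a result about sutured Floer homology~\cite{Ju}, and the same argument applies to the branched cover itself.

\begin{theorem}\label{sutured}
Let $\pi\colon\wt M\to M$ be a regular cover of connected balanced sutured manifolds whose deck group is a finite $p$--group. For each $\spinc$ structure $\ft$ on $\wt M$,
\[
\dim\SFH(\wt M,\ft;\F_p)\ \geq\sum_{\pi^*\s=\ft}\dim\SFH(M,\s;\F_p).
\]
If the degree is $p$ and $\ft$ is invariant, this comes from a spectral sequence as in Theorem~\ref{main}.
\end{theorem}

\begin{theorem}\label{closed}
If $K\subset Y$ is nullhomologous and $n$ is a power of the prime $p$, then for each $\ft$,
\[
\dim\HF(\Sigma_n(K),\ft;\F_p)\ \geq\sum_{\pi^*\s=\ft}\dim\HF(Y,\s;\F_p).
\]
\end{theorem}

For $p=2$, Theorem~\ref{closed} is due to Hendricks, Lidman and Lipshitz~\cite{HLL}, extending~\cite{HLS}. They also explain the $\spinc$ splitting of Large's spectral sequence. Lidman and Manolescu~\cite{LM} proved an analogue of Theorem~\ref{sutured} for covers between rational homology spheres, using Seiberg--Witten theory. Certain unbranched double covers are treated in~\cite{LT,La,BP}.

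Our main tool is a move on Heegaard diagrams in which two branch points cross an attaching curve in opposite directions. We show that it preserves localized equivariant Floer homology, and use it to reduce to the disconnected cover, whose complex is a $p$th tensor power. No localization theorem for Lagrangian Floer homology is needed. The comparison with a tensor power goes back to~\cite{LT,Se15,La}. The method of checking an equivariant map one action level at a time is that of Seidel~\cite{Se15} and of Shelukhin and Zhao~\cite{SZ}. For Theorem~\ref{realize} we build diagrams whose Floer complexes contain the independence complex of a given graph. Such complexes appear in Khovanov homology in~\cite{GMS}.

Section~\ref{prelim} fixes conventions for diagrams and their covers, and Section~\ref{borel} sets up the equivariant complex. In Section~\ref{moving} we move branch points and prove the spectral sequences and inequalities. Section~\ref{complexes} associates a tangle to a simplicial complex. In Section~\ref{knots} we close the tangle to a knot and prove Theorem~\ref{realize} and its corollaries. An appendix contains a computation in charts.

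\section{Heegaard Floer homology preliminaries}\label{prelim}

We use the language of~\cite{Ju}. A \emph{diagram} $\D=(S,\al,\be)$ is a compact oriented surface with two transverse families of $d$ disjoint circles, such that every component of $S\setminus\al$ and of $S\setminus\be$ meets $\partial S$. It presents a balanced sutured manifold $M$, which is homotopy equivalent to $S$ with disks attached along the curves. Deleting disks around the basepoints of a pointed or doubly pointed Heegaard diagram exhibits $\HF$ and $\HFK$ as sutured Floer homology groups.

A component of $S\setminus(\al\cup\be)$ is a \emph{boundary region} if it meets $\partial S$, and an \emph{interior region} otherwise. A \emph{domain} is an integer combination $D$ of interior regions. Put $c(D)=\partial(\partial D\cap\be)$, a $0$--chain on $\al\cap\be$. The domain runs from the generator $\x$ to the generator $\y$ if $c(D)=\x-\y$, and it is \emph{periodic} if $c(D)=0$. Two generators are joined by a domain exactly when their difference class $\epsilon(\x,\y)\in H_1(M)$ vanishes, that is, when they have the same $\spinc$ structure. The diagram is \emph{admissible} if no nonzero periodic domain is nonnegative.

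To fix signs, we give each curve a spin structure and give the tori $\mathbb T_{\al},\mathbb T_{\be}\subset\Sym^d(S)$ the product structures. These orient the moduli spaces as in~\cite{Se08}. Unless we say otherwise, each curve has its Lie group spin structure. This is the convention of Abouzaid and Manolescu~\cite{AM}, who prove invariance of the resulting groups. If $H_2(M)=0$, as for knots in $S^3$ and their lifts to covers of prime power degree, all orientation systems give the same groups.

\subsection{Heegaard diagrams of branched covers}

A finite cover of $M$ is presented by the preimage $\wt\D$ of $\D$. A generator $\x$ of $\D$ has a total preimage $\pi^{-1}\x$, whose $\spinc$ structure is the pullback of that of $\x$. For the $n$--fold cyclic cover of a knot exterior, $\wt\D$ is a doubly pointed diagram for $(\Sigma_n(K),K)$. If $\x$ lies in the summand $(\s,i)$, then $\pi^{-1}\x$ lies in $(\pi^*\s,i)$; this may be taken as the definition of $\pi^*\s$. The Alexander gradings of arbitrary generators of $\wt\D$ satisfy
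\begin{equation}\label{alex}
n\bigl(A(\y)-A(\y')\bigr)=\pm\lk\bigl(\pi_*\epsilon(\y,\y'),K\bigr).
\end{equation}
See~\cite[Section 3]{Le}; the arguments there apply in any $Y$. We will also need branch points in interior regions.

\begin{definition}
Fix a prime $p$. A \emph{branching datum} on $\D$ is a finite set $B$ of interior points of $S\setminus(\al\cup\be)$, with a homomorphism $\rho\colon H_1(S\setminus B)\to\Z/p$ which vanishes on the attaching curves and equals $1$ on a small positive loop around each point of $B$. It is \emph{integral} if $\rho$ lifts to a homomorphism to $\Z$ with the same properties.
\end{definition}

A branching datum gives a branched cover $\pi\colon\wt S\to S$ and a diagram $\wt\D=(\wt S,\wt\al,\wt\be)$ with an action of $G=\Z/p$. The generators fixed by $G$ are the $\pi^{-1}\x$.

Suppose that $\D$ is admissible. Then zero is not in the convex hull of the vectors $c(R)$, where $R$ runs over the interior regions. So there is a function $a\colon\al\cap\be\to\mathbb R$ with $a(c(R))>0$ for all such $R$. We choose its values linearly independent over $\mathbb Q$. The \emph{action} $\A$ of a generator of $\D$ or $\wt\D$ is the sum of $a$, respectively $a\circ\pi$, over its coordinates. Distinct generators of $\D$ have distinct actions, and $\A(\pi^{-1}\x)=p\A(\x)$.

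Pick a point $z_R\notin B$ in each interior region. If $D$ is a domain from $\x$ to $\y$ in $\wt\D$, then applying $a\circ c$ to $\pi_*D$ gives
\begin{equation}\label{area}
\A(\x)-\A(\y)=\sum_R a(c(R))\sum_{z\in\pi^{-1}(z_R)}n_z(D).
\end{equation}
We call the right side the \emph{area} of $D$. It is positive when $D$ is nonnegative and nonzero, so $\wt\D$ is admissible.

\section{Spectral sequences for equivariant Floer homology}\label{borel}

In this section and the next, coefficients are in $\F_p$ and $\D$ is an admissible diagram with a branching datum. We use the Borel construction of~\cite{SS,Se15}, in the form given for $\Z/p$ in~\cite{SZ}. It requires only the usual transversality, compactness and gluing theorems for families of almost complex structures, which we take as known.

A complex structure on $S$ induces a $G$--invariant complex structure $J_0$ on $\Sym^{pd}(\wt S)$. We use only small perturbations of $J_0$. We require that they keep the divisor $\{z\}\times\Sym^{pd-1}(\wt S)$ holomorphic whenever $z$ lies over some $z_R$, or over a boundary region and outside a thin neighborhood of the curves. Holomorphic curves then have nonnegative domains and stay away from $\partial\wt S$, as in~\cite{OS,Ju}. Each lifted curve inherits the spin structure of its image. For odd $p$ the action of $G$ on the tori lifts uniquely to their spin structures, and $G$ acts trivially on the orientation line of a fixed generator. For $p=2$ there are no signs.

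Let $G$ act on $\mathbb S^\infty\subset\mathbb C^\infty$ by scalars. As in~\cite{SZ}, choose an invariant Morse--Smale gradient field with one orbit of critical points in each index. We take it tangent to each $\mathbb S^{2N+1}$ and compatible with the shift of coordinates, which raises the index by two. Choose generic paths of almost complex structures $J_{v,t}$, for $v\in\mathbb S^{2N+1}$, with $J_{gv,t}=g_*J_{v,t}$. Equivariance does not obstruct transversality, because $G$ acts freely on the sphere.

Consider the complex generated by pairs consisting of a critical point in $\mathbb S^{2N+1}$ and a generator of $\wt\D$. Its differential counts, modulo translation, pairs $(w,u)$ of an upward gradient line and a strip satisfying
\[
\partial_su+J_{w(s),t}(u)\,\partial_tu=0.
\]
The \emph{Borel complex} $C_N$ is the quotient of this complex by $G$. A $G$--invariant set $\fT$ of $\spinc$ structures gives a summand $C_N(\fT)$. By~\eqref{area}, the generators of action at most $\eta$ span a subcomplex $C_N^{\leq\eta}$. Put
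\[
h_N(\eta)=\dim H(C_N^{\leq\eta}).
\]
We write $O(1)$ for a quantity bounded independently of $N$.

In the associated graded complex of the action filtration, a fixed generator contributes the Morse cochains of the lens space $L_N=\mathbb S^{2N+1}/G$, with homology of dimension $2N+2$. A free orbit of generators contributes those of $\mathbb S^{2N+1}$, with homology of dimension $2$. Hence \emph{a subquotient of the filtration without fixed generators has homology of dimension $O(1)$.}

Continuation maps for changes of the perturbation or of the complex structure on the surface are filtered, and induce the identity on the associated graded complex. So $h_N(\eta)$ is independent of these choices, and is unchanged when a branch point moves within its region. It is also unchanged when a branch point enters a boundary region along a path from $\partial S$, or leaves along one. Indeed the two covers agree away from the path, which no holomorphic curve meets.

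\begin{proposition}\label{specseq}
There is a number $r(\fT)$ such that $\dim H(C_N(\fT))=(2N+2)\,r(\fT)+O(1)$. There is a spectral sequence with $E^1=\SFH(\wt\D,\fT)\otimes\Lambda$ whose $E^\infty$ page has dimension $2r(\fT)$ over $\F_p(\!(q)\!)$.
\end{proposition}

\begin{proof}
Choose the family $J_{v,t}$ over all of $\mathbb S^\infty$ and invariant under the shift, as in~\cite{Se15,SZ}. With $q$ acting by the shift, we obtain a finitely generated free complex
\[
C=\CF(\wt\D,\fT)\otimes\F_p[[q]]\langle1,\theta\rangle
\]
such that $C/q^{N+1}C=C_N(\fT)$. By the structure theorem for modules over $\F_p[[q]]$, the homology of this quotient has dimension $(N+1)\dim H(C[q^{-1}])+O(1)$. Filtering $C[q^{-1}]$ by Morse index gives the spectral sequence. It converges because $C$ is finitely generated.
\end{proof}

Our task is to compute $r(\fT)$. We begin with the disconnected cover.

\begin{lemma}\label{trivial}
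If $B=\emptyset$ and $\rho=0$, then for every $\eta$,
\begin{equation}\label{goal}
h_N(p\eta)=(2N+2)\dim H\bigl(\CF(\D)^{\leq\eta}\bigr)+O(1).
\end{equation}
\end{lemma}

\begin{proof}
The tori lie in the component $\Sym^d(S)^p$. Use the $p$--fold product of a regular path for $\D$, independently of $v$. Then $C_N$ is the cochain complex of $L_N$ with coefficients in $\CF(\D)^{\otimes p}$, on which $G$ acts by cyclic permutation with Koszul signs. The subcomplex $(\CF(\D)^{\leq\eta})^{\otimes p}$ contains every fixed generator of action at most $p\eta$, so it computes $h_N(p\eta)$ up to $O(1)$. It is equivariantly quasi-isomorphic to $H^{\otimes p}$, where $H=H(\CF(\D)^{\leq\eta})$. Finally, $H^{\otimes p}$ is the sum of $\dim H$ trivial representations and a free $\F_p[G]$--module.
\end{proof}

\subsection{Triangle maps}

Choose disjoint thin annuli $U_i\supset\alpha_i$ which miss the points $z_R$ and meet $\be$ in short arcs, one through each point of $\alpha_i\cap\be$. Let $\D'=(S,\al',\be)$ be a second diagram with $\rho(\alpha_i')=0$, in which $\alpha_i'$ lies in $U_i$ except possibly for arcs in boundary regions of $\D$. Each $y\in\al'\cap\be$ shares its short arc with one point $\bar y\in\al\cap\be$. Set $a(y)=a(\bar y)$.

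Formula~\eqref{area} then holds for strips in $\wt\D'$, and for triangles from a generator of one lifted diagram to a generator of the other. To see this, push the domain down to $S$ and collapse each $U_i$ onto $\alpha_i$. The part of the boundary on $\be$ shows that the result has corner chain $\overline{\pi\x}-\overline{\pi\y}$.

\begin{lemma}\label{triangle}
Let $C_N$ and $C_N'$ be summands of the Borel complexes of $\wt\D$ and $\wt\D'$, in either order, given by invariant sets of $\spinc$ structures. Let $\Theta\in\mathbb T_{\wt\al}\cap\mathbb T_{\wt\al'}$ be fixed by $G$. Suppose that the triple diagram is admissible and that the following hold for $J_0$.
\begin{enumerate}
\item All holomorphic strips leaving $\Theta$ are regular, and $\partial\Theta=0$.
\item Holomorphic strips of area zero in $\wt\D$ and $\wt\D'$ are constant.
\item Each action level contains either no fixed generator of $C_N$ or $C_N'$, or exactly one of each. In the second case exactly one holomorphic triangle with corner $\Theta$ runs from the first to the second. Its linearized operator is injective, and its cokernel has no nonzero $G$--invariant vector.
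\end{enumerate}
Then $\dim H(C_N^{\leq\eta})=\dim H(C_N'^{\,\leq\eta})+O(1)$ for every $\eta$.
\end{lemma}

\begin{proof}
Fix $N$. We take all perturbations of $J_0$ to be very small and to vanish on a small neighborhood $\mathcal U$ of the generators. Choose generic structures $J^\Delta_{v,z}$, depending equivariantly on $v\in\mathbb S^{2N+1}$ and on a point $z$ of the triangle. They are to equal $J_0$ on the end at $\Theta$, and the families defining $C_N$ and $C_N'$ on the other two ends. Let $\chi$ be a real function on the triangle which equals the coordinate $s$ far along those two ends. We take it to vanish except on portions of these ends which the triangles in (3) map well inside $\mathcal U$.

Count rigid pairs $(w,u)$, where $w$ is a parametrized gradient line and $u$ is holomorphic for $J^\Delta_{w(\chi(z)),z}$. This defines a map $\Phi\colon C_N\to C'_N$. The ends of the one-dimensional moduli spaces at which a strip breaks off at $\Theta$ cancel by (1). The other ends show that $\Phi$ is a chain map, and it is filtered by~\eqref{area}. It suffices to prove that on each action level the cone of $\Phi$ has homology of dimension $O(1)$.

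By (2) and Gromov compactness, each action level is a direct sum of Morse complexes of spheres and at most one Morse complex of $L_N$. The spheres contribute $O(1)$. So we need only study the component of $\Phi$ between two copies of the Morse complex of $L_N$.

Let $u_0$ be the triangle in (3), and let $W$ be a $G$--invariant complement to the image of its linearized operator. Triangles of area zero cannot break at the two ends just discussed, by (2). Nor can they break at $\Theta$, since $u_0$ is their only possible limit.\footnote{We include broken configurations in the uniqueness assertion of (3). In both applications this is checked by showing that no domain leaving $\Theta$ fits inside the domain of a triangle of area zero.} So by Gromov compactness every triangle being counted is close to $u_0$. By our choice of $\chi$, its equation depends only on $v=w(0)$. The linearization is injective, so the implicit function theorem gives, for each $v$, a unique $u$ near $u_0$ with $\bar\partial_{J^\Delta_v}u\in W$. Call this vector $\psi(v)$. The map $\psi\colon\mathbb S^{2N+1}\to W$ is equivariant, and it is transverse to zero by genericity.

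Thus we are counting gradient lines with $\psi(w(0))=0$. Up to one overall sign, their signs are given by an orientation of $W$. This count is the Morse-theoretic cup product with the class dual to $\psi^{-1}(0)/G$, which is the Euler class of $W$. Since $W^G=0$, that class is a nonzero multiple of $q^{\dim W/2}$ for odd $p$, and is $\theta^{\dim W}$ for $p=2$. Here $\theta$ and $q$ generate $H^1(L_N)$ and $H^2(L_N)$. Multiplication by it on $H^*(L_N;\F_p)$ has kernel and cokernel of dimension at most $\dim W$.
\end{proof}

\section{Moving branch points}\label{moving}

Suppose that two branch points lie next to $\alpha_i$, one on each side. An \emph{exchange} moves both of them across $\alpha_i$. Their contributions to $\rho(\alpha_i)$ cancel, so the result is again a branching datum.

\begin{proposition}\label{exchange}
An exchange alters each $h_N(\eta)$ by $O(1)$, provided that afterwards $\alpha_i$ is given a suitable spin structure. This is either always the old spin structure or always the opposite one, depending only on $p$.
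\end{proposition}

\begin{proof}
Take $i=1$. Instead of moving the points, we move the curve. For each $j$, let $\alpha_j'\subset U_j$ meet each short arc once and meet $\alpha_j$ in two points $\theta_j^\pm$, so that two bigons run from $\theta_j^+$ to $\theta_j^-$. Arrange that each bigon of $\alpha_1$ contains one of the two branch points, and that the annuli contain no other branch points. An isotopy carrying $\al'$ back to $\al$ effects the exchange. Let $\Theta$ consist of all lifts of the $\theta_j^+$. We check the hypotheses of Lemma~\ref{triangle}.

For $j>1$, the preimage of $U_j$ is $p$ copies of the picture downstairs. Over $U_1$ each bigon has as preimage a single $2p$--gon. The lifts of $\alpha_1$ and $\alpha_1'$ therefore meet in a cycle of length $2p$, and a generator uses either all lifts of $\theta_1^+$ or all lifts of $\theta_1^-$. Every other region of $(\wt S,\wt\al',\wt\al)$ is a boundary region. So a nonnegative domain leaving $\Theta$ is a disjoint union of bigons and at most one $2p$--gon. Each of these has a unique holomorphic representative, which is regular of index one; for the $2p$--gons this is Lemma~\ref{charts}.

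For $j>1$ we give $\alpha_j'$ the spin structure of $\alpha_j$, and the bigons cancel in pairs as usual. The two $2p$--gons end at the same generator, so they cancel if $p=2$. Together their boundaries run once around each of the $p$ lifts of $\alpha_1$ and of $\alpha_1'$. For odd $p$, changing the spin structure of either curve therefore reverses their relative sign. So they cancel for exactly one spin structure on $\alpha_1'$. Whether it agrees with that on $\alpha_1$ is determined by the picture over $U_1$, which depends only on $p$. This proves (1).

Hypothesis (2) holds because every interior region of $\D$ or $\D'$ contains some $z_R$. A nonnegative periodic domain of the triple diagram has area zero, so it lies over the bigons. Any periodic domain lying over the bigons has opposite multiplicities on the two sides of each lift of $\theta_j^-$, and is determined by these. Hence the triple diagram is admissible.

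A fixed generator $\pi^{-1}\x$ has the same action as $\pi^{-1}\x'$, where $\x'$ is the nearest generator of $\D'$. The coordinates of $\x$ and $\x'$ in $U_j$ form with $\theta_j^+$ a small triangle inside one of the bigons. Let $D$ be the preimage of these triangles. It has multiplicity zero near the lifts of the $\theta_j^-$. By the last paragraph it is the only nonnegative domain with its corners, and no domain leaving $\Theta$ fits inside it. Its components are embedded triangles and at most one $3p$--gon, which occurs if the small triangle in $U_1$ contains a branch point. Embedded triangles have unique, regular representatives. Lemma~\ref{charts} handles the $3p$--gon, and (3) follows.
\end{proof}

Call $\D$ \emph{open} if each $\alpha_i$ has a point $u_i$ with a boundary region immediately to its left, and a point $u_i'$ with a boundary region immediately to its right. Any diagram can be made open by finger moves of $\al$ along arcs to $\partial S$ in $S\setminus(\al\cup B)$. Finger moves preserve admissibility.

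\begin{theorem}\label{integral}
Let $\D$ be open and admissible, with an integral branching datum. For each $G$--invariant set $\fT$ of $\spinc$ structures of $\wt\D$,
\[
r(\fT)=\sum_{\pi^*\s\in\fT}\dim\SFH(\D,\s).
\]
Here $\pi^*\s$ is the $\spinc$ structure of $\pi^{-1}\x$ for a generator $\x$ in $\s$.
\end{theorem}

\begin{proof}
We first prove~\eqref{goal} for this datum. Let $\xi$ be the integral lift of $\rho$. Join each point of $B$ to $\partial S$ by a path in $S\setminus\be$. After we subtract intersection with these paths, $\xi$ is dual to a class in $H_1(S,\partial S)$ having zero intersection with each $\beta_j$. Such a class comes from $H_1(S\setminus\be,\partial S)$, which is generated by paths with both ends on $\partial S$. Thus $\xi$ is intersection with a finite collection of paths in $S\setminus\be$, all starting on $\partial S$. One path ends at each point of $B$, and the rest end on $\partial S$.

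Since $\xi(\alpha_i)=0$, the paths cross $\alpha_i$ the same number $k_i$ of times in each direction. We may suppose $k_i$ even, by adding a path which crosses at $u_i$ and returns at once.

Start from the trivial datum, and let branch points travel in from $\partial S$. At each moment $\rho$ is intersection with their tracks. First use $k_i$ exchanges to bring $k_i$ spare points across $\alpha_i$ at $u_i$, and $k_i$ more across at $u_i'$. Then send one point along each of our paths. Whenever it has to cross $\alpha_i$, exchange it with a spare point which goes back across $\alpha_i$ in the opposite direction, and let that spare point retrace its route to $\partial S$.

At the end all the spare points are gone and the datum is $(B,\rho)$. The curve $\alpha_i$ has taken part in $3k_i$ exchanges, an even number, so it has its original spin structure. Lemma~\ref{trivial} and Proposition~\ref{exchange} now give~\eqref{goal}.

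To separate the $\spinc$ structures, let $e(\x)=\pm1$ be the change in $\dim H(\CF(\D)^{\leq\eta})$ as $\eta$ passes $\A(\x)$. By~\eqref{goal}, $h_N$ changes by $(2N+2)e(\x)+O(1)$ at the level $p\A(\x)$. The dimension of the homology of a summand changes by $O(1)$ at any level where that summand has no fixed generator. Therefore
\[
\dim H(C_N(\fT))=(2N+2)\sum_{\pi^{-1}\x\in\fT}e(\x)+O(1).
\]
The sum of $e(\x)$ over the generators in a $\spinc$ structure $\s$ is $\dim\SFH(\D,\s)$.
\end{proof}

This is all that is needed for knots. For a general sutured cover we must remove the integrality hypothesis. We do so with a version of the large surgery argument of~\cite{OSknot,Ra}.

\begin{proof}[Proof of Theorem~\ref{sutured}]
A $p$--group has a subnormal series with quotients $\Z/p$, and the inequalities compose. So we may assume that the degree is $p$. We may also assume that $\ft$ is invariant, since otherwise the sum is empty. By Proposition~\ref{specseq}, it suffices to show that $r(\ft)=\sum_{\pi^*\s=\ft}\dim\SFH(M,\s)$ for some diagram $\D$.

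The cover is given by a datum with $B=\emptyset$. Attaching one-handles to $\partial S$ changes neither generators nor domains, so we may assume $S\setminus\al$ connected. The $\beta_j$ have dual arcs, so $\rho$ lifts to $\xi\colon H_1(S)\to\Z$ vanishing on $\be$. Running the Euclidean algorithm by handleslides, we arrange that $\xi(\alpha_i)=0$ for $i>1$. Make $\D$ admissible and open. If $\kappa=\xi(\alpha_1)$ is zero, Theorem~\ref{integral} applies. Suppose then that $\kappa\neq0$.

Take a spiral with $2m$ turns in $U_1$, which enters near $u_1$, crosses $\alpha_1$ once at its middle, and leaves near $u_1'$. Extend its ends through boundary regions to $\partial S$, and join them over a new one-handle to form a curve $\alpha_1'$. Extend $\xi$ over the handle so that $\xi(\alpha_1')=0$. For $i>1$ let $\alpha_i'$ be a small perturbation of $\alpha_i$ as before. The diagram $\D'$ is open and its datum is integral. No periodic domain involves $\alpha_1'$ or its lifts, because of the handle. It follows that $\D'$ and the lifted triple diagram are admissible.

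The generators of $\D'$ are pairs $(\x,k)$, where $\x$ is a generator of $\D$ and $k$ counts turns from the middle of the spiral. Applying $\xi$ to difference classes gives an integer grading $g$, with $g(\x,k)=g(\x,0)\pm k\kappa$ and with $g(\x,0)$ independent of $m$. Fix a set $I$ of $|\kappa|$ consecutive integers. For large $m$, each $\x$ has exactly one $k$ with $g(\x,k)\in I$.

Upstairs, $\frac1p\xi\circ\pi_*$ defines a $G$--invariant grading $\wt g$ with $\wt g(\pi^{-1}\y)=g(\y)$. Let $\fT'$ consist of the generators $\y$ of $\wt\D'$ such that $\wt g(\y)\in I$ and $\bar\y$ lies in $\ft$. Domains collapse to domains, so $\fT'$ is an invariant union of $\spinc$ classes. Its fixed generators correspond bijectively to those of $\ft$, preserving action.

Let $\Theta$ consist of the lifts of $\alpha_1\cap\alpha_1'$ and of the $\theta_i^+$ for $i>1$. The only domains leaving $\Theta$ are unions of the usual bigons, so hypothesis (1) of Lemma~\ref{triangle} holds. A $J_0$--holomorphic curve of area zero is a product of curves in the components of the $\pi^{-1}(U_i)$, which are annuli. For $i>1$ these factors are as in Proposition~\ref{exchange}. In the universal cover of $U_1$, the lifts of $\alpha_1$, of the spiral and of the short arcs are straight lines in three directions. They bound no bigons. For the appropriate direction of spiralling they bound exactly one triangle from each $y$ to $\bar y$, and it is regular. So Lemma~\ref{triangle} applies and gives $r(\ft)=r(\fT')$.

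Downstairs, consider the summand of $\CF(\D')$ spanned by the $\y$ with $\pi^{-1}\y\in\fT'$. The ordinary triangle map sends it to $\bigoplus_{\pi^*\s=\ft}\CF(\D,\s)$. By the same count this map is bijective on each action level, so it is an isomorphism. Theorem~\ref{integral} for $\D'$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} and Corollary~\ref{rank}]
Apply Theorem~\ref{sutured} to the cyclic covers of the exterior of $K$, with two meridional sutures. These sutures lift to two meridians, and the $\spinc$ structures of the exterior are the pairs $(\s,i)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{closed}]
By induction it is enough to treat $n=p$. Take a doubly pointed diagram for $K$, delete a disk around $w$, and put $B=\{z\}$. Intersection with the Seifert surface defines an integral branching datum. The diagrams $\D$ and $\wt\D$ compute $\HF(Y)$ and $\HF(\Sigma_p(K))$. Make $\D$ admissible and open by isotopies missing $z$, and apply Theorem~\ref{integral} and Proposition~\ref{specseq}.
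\end{proof}

\section{Heegaard diagrams associated to simplicial complexes}\label{complexes}

From now on $G=\Z/n$ and $X$ is as in Theorem~\ref{realize}. Nothing from Sections~\ref{borel} and~\ref{moving} is needed for that theorem. Replacing $X$ by its suspension only shifts gradings. So we may assume that $X$ is nonempty and that every nonempty face is incomparable with some other face.

A set of vertices of a graph is \emph{independent} if no edge or loop has both ends in it. The independent sets form a simplicial complex $\Ind(\cdot)$.

\begin{lemma}\label{graph}
There is a finite graph $\wt\Gamma$ with a free $G$--action and no isolated vertices, such that $\Ind(\wt\Gamma)\simeq X$ and $\Ind(\Gamma)\cong X^G$, where $\Gamma=\wt\Gamma/G$. Every component of $\wt\Gamma$ is $G$--invariant.
\end{lemma}

\begin{proof}
The vertices are the pairs $(F,g)$, with $F$ a nonempty face and $g\in G$. The action is diagonal. Put in one edge for each \emph{ordered} pair of vertices whose faces are incomparable; then the action on the graph is free. The complex $\Ind(\wt\Gamma)$ projects to the barycentric subdivision of $X$. The preimage of each simplex is a simplex, so the projection is a homotopy equivalence.

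The vertices of $\Gamma$ correspond to faces. Distinct translates of a face are incomparable, so the vertices without loops are the invariant faces. Hence $\Ind(\Gamma)$ is the complex of chains of invariant faces, which is $X^G$. Finally, a vertex and any translate of it are adjacent or have a common neighbor.
\end{proof}

\begin{lemma}\label{polygons}
There is a closed Heegaard diagram $(\widehat S,\al,\be)$ for $S^3$ with the following features.
\begin{enumerate}
\item It has a generator $\x_0$ containing a point $x_e$ for each edge $e$ of $\Gamma$.
\item For each vertex $v$ it has a region $P_v$ which is a $2\deg(v)$--gon. Its corners alternate between the points $x_e$, one for each half-edge at $v$, and \emph{free corners}, which lie neither in $\x_0$ nor on another polygon. The former have sign $-$ in $c(P_v)$ and the latter have sign $+$.
\item The polygons touch only at the points $x_e$, where they occupy opposite quadrants. Their union deformation retracts to a copy of $\Gamma$.
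\item Each attaching curve has a segment which is not a side of a polygon.
\end{enumerate}
\end{lemma}

\begin{proof}
Draw $\Gamma$ on a sphere, with crossings. Remove each crossing by adding a handle, carrying the two curves of a stabilization. Call these curves auxiliary. At the middle of each edge $e$, stabilize again, with curves $\alpha_e$ and $\beta_e$ meeting in a point $x_e$. Route $e$ diagonally through $x_e$, so that it meets $\alpha_e\cup\beta_e$ nowhere else. We use the two quadrants which contribute $-x_e$ to $c$. This is a diagram for $S^3$ with a unique generator $\x_0$.

If auxiliary $\alpha$ curves cross a half-edge of $e$, take the crossing nearest to $x_e$ and slide that curve along $e$ over $\alpha_e$. This removes one crossing with $\Gamma$ and creates none. Repeat, and then treat the auxiliary $\beta$ curves in the same way. Now $\Gamma$ meets the attaching curves only at the $x_e$, and $\x_0$ is still a generator.

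Travelling from $x_e$ along a half-edge, we leave $\alpha_e$ on one side and $\beta_e$ on the other. The side is the same for all half-edges. Consider the sector at a vertex between consecutive half-edges. Push a thin finger of the $\alpha$ curve of one half-edge, and a thin finger of the $\beta$ curve of the other, alongside $\Gamma$ until their tips cross near the vertex. Keep the fingers closer to $\Gamma$ than any auxiliary curve. After doing this in every sector, the region containing $v$ is the required polygon $P_v$.
\end{proof}

Delete an open disk from every region other than the $P_v$, and number these disks $0,\dots,k$. Call the resulting diagram $\D_0$ and its sutured manifold $M_0$. With only disk $0$ deleted we would have a diagram for $D^2\times I$. So $M_0$ is the exterior of a tangle $T_0\subset D^2\times I$ with $k$ strands, each running from the bottom to the top. The group $H_1(M_0)$ is free on the meridians $\mu_1,\dots,\mu_k$.

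\begin{lemma}\label{free}
There is a connected $G$--cover $\wt M_0\to M_0$ extending $\wt\Gamma\to\Gamma$, and $H_1(\wt M_0)$ is torsion-free.
\end{lemma}

\begin{proof}
The punctured surface retracts to the union of the polygons, the attaching curves and some arcs. By Lemma~\ref{polygons}(4), the disk attached along each curve can then be collapsed from a free segment. What remains is the union of the polygons with vertices and edges attached. So $M_0$ is homotopy equivalent to a graph containing $\Gamma$ as a subgraph. The cover extends over this graph, and its total space is a graph, connected by the last part of Lemma~\ref{graph}.
\end{proof}

\begin{lemma}\label{class}
The generators $\x$ of $\D_0$ with $\epsilon(\x_0,\x)=0$ are
\[
\x_\sigma=\x_0+\sum_{v\in\sigma}c(P_v),
\]
where $\sigma$ runs over the independent sets of $\Gamma$, including the empty set. The same holds in the lifted diagram $\wt\D_0$, with $\pi^{-1}\x_0$ and $\wt\Gamma$ in place of $\x_0$ and $\Gamma$.
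\end{lemma}

\begin{proof}
The $P_v$ are the only interior regions, so $\x-\x_0=\sum n_vc(P_v)$ for some integers $n_v$. The coefficient at a free corner of $P_v$ shows that $n_v\in\{0,1\}$. The coefficient at $x_e$ shows that $n_u+n_v\leq1$, where $u$ and $v$ are the ends of $e$. Thus the vertices with $n_v=1$ are independent. Conversely, the polygons of an independent set are embedded and disjoint. Replacing their corners in $\x_0$ by their free corners leaves one point on each curve, so gives a generator. Upstairs the polygons lift to polygons arranged along $\wt\Gamma$, and the argument is the same.
\end{proof}

\section{From tangles to knots}\label{knots}

We now embed $M_0$ in a knot exterior so that the generators of Lemma~\ref{class} fill out a whole summand, both downstairs and upstairs. Linking numbers will separate them from most other generators. A finite quotient of the fundamental group will separate them from the rest.

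\subsection{A finite quotient}

Let $\mathcal E\subset H=H_1(\wt M_0)$ be the finite set of classes $\epsilon(\pi^{-1}\x_0,\x)$, where $\x$ is a generator of $\wt\D_0$. By Lemma~\ref{free} there is a prime $\ell$ dividing neither $n$ nor any nonzero element of $\mathcal E$. Let $\tau$ be the deck transformation given by $1\in G$, and put
\[
\mathsf N=1+\tau+\dots+\tau^{n-1},\qquad V=H/(\ell H+\mathsf NH).
\]
Let $Q$ be the quotient of $\pi_1(M_0)$ by the kernel of $\pi_1(\wt M_0)\to V$. It is a finite extension of $G$ by $V$. Let $\mathcal C\subset Q$ be the preimage of $1\in G$.

\begin{lemma}\label{quotient}
The set $\mathcal C$ is a conjugacy class which generates $Q$, and $c^n=1$ for $c\in\mathcal C$. If $\delta\in\mathcal E$ maps to zero in both $H_1(M_0)$ and $V$, then $\delta=0$.
\end{lemma}

\begin{proof}
A vector $v\in V$ fixed by $\tau$ satisfies $nv=\mathsf Nv=0$, so it vanishes. Hence $1-\tau$ is invertible on $V$, and conjugation by $V$ is transitive on the coset $\mathcal C$. This coset generates $Q$. The element $c^n\in V$ is fixed by $\tau$, so it is trivial.

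If $\pi_*\delta=0$, then its transfer $\mathsf N\delta$ is zero. If also $\delta\equiv\mathsf Nh$ modulo $\ell H$, then $n\delta\equiv\mathsf N^2h\equiv\mathsf N\delta=0$. So $\ell$ divides $\delta$, and $\delta=0$.
\end{proof}

A \emph{coloring} of an oriented tangle or link is a homomorphism from the fundamental group of its exterior to $Q$ which sends positive meridians into $\mathcal C$. The next lemma uses the stabilization argument for Hurwitz orbits due to Conway and Parker; see~\cite[Appendix]{FV} and~\cite{EVW}.

\begin{lemma}\label{hurwitz}
Let $T$ be a colored tangle whose strands all run from bottom to top. After adding suitably colored vertical strands at its side, there is a braid $b$ such that the closure of $Tb$ is a knot over which the coloring extends. The number of added strands can be taken arbitrarily large.
\end{lemma}

\begin{proof}
Let $\mathcal M$ be the monoid with generators $[c]$, for $c\in\mathcal C$, and relations $[c][c']=[cc'c^{-1}][c]$. Two words are equal in $\mathcal M$ exactly when they are the two ends of a colored braid. Each block $[c]^n$ is central, since $c^n=1$. So $Z=\prod_c[c]^n$ is central and divisible by every generator, and $\mathcal M[Z^{-1}]$ is a group.

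Sending a Wirtinger generator of color $c$ to $[c]$ defines a homomorphism from the group of $T$ to $\mathcal M[Z^{-1}]$. Evaluating it on a loop around all the strands shows that the bottom and top words of $T$ agree there. They therefore agree in $\mathcal M$ after multiplication by $Z^r$, for all large $r$. Add vertical strands colored by such a $Z^r$, with $r\geq1$. Then the coloring extends over the closure of $Tb$ for some $b$. Choose $b$ so that this closure has as few components as possible.

Suppose that a braid $b'$, applied to the top word, gives two strands the same color. We may assume them adjacent, by passing one over the strands between them. Inserting $b'$, then a half twist of these two strands, then $b'^{-1}$ preserves the coloring. This would merge their components if they were different. So the two strands lie on the same component.

In particular all strands of color $c$ in the top word lie on one component $K_c$. Move a block $[c]^n$ next to a strand of another color $c'$, which changes no colors, and pass that strand over the block. The block now has color $c'cc'^{-1}$, so $K_c=K_{c'cc'^{-1}}$. As $\mathcal C$ is a single conjugacy class generating $Q$, the closure is connected.
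\end{proof}

Choose positive integers $\nu_1,\dots,\nu_k$, with $\nu_j$ congruent modulo $n$ to the image of $\mu_j$ in $G$. Define $\xi_0\colon H_1(M_0)\to\Z$ by $\xi_0(\mu_j)=\nu_j$. Taking $n\ll\nu_1\ll\dots\ll\nu_k$ ensures that $|\xi_0|>n$ on the nonzero elements of $\pi_*\mathcal E$.

Replace the $j$th strand of $T_0$ by $\nu_j$ parallel copies. The image of $\mu_j$ in $Q$ is a product of $\nu_j$ elements of the coset $\mathcal C$. So by van Kampen's theorem $\pi_1(M_0)\to Q$ extends to a coloring of the new tangle. Apply Lemma~\ref{hurwitz} to obtain a tangle $T$ and a braid $b$. We take the number $\nu\geq3$ of strands so large that
\begin{equation}\label{gap}
n<|\xi_0(\pi_*\delta)|<\nu-1\qquad\text{for all }\delta\in\mathcal E\text{ with }\pi_*\delta\neq0.
\end{equation}

Let $K_m\subset S^3$ be the closure of $Tb$ followed by $m$ full twists, where $m$ is a positive multiple of $|Q|$. A full twist conjugates all colors by their product, so the coloring extends over $K_m$. The exterior of $K_m$ contains $M_0$, and linking number with $K_m$ restricts to $\xi_0$. Hence $\wt M_0\subset\Sigma_n(K_m)\setminus K_m$. The coloring shows that the quotient map to $V$ factors as
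\begin{equation}\label{factor}
H\longrightarrow H_1\bigl(\Sigma_n(K_m)\setminus K_m\bigr)\longrightarrow V.
\end{equation}

\subsection{A Heegaard diagram for $K_m$}

Write $\widehat S=S\cup D'$, where $D'$ is a small disk inside the deleted disk $0$. Then $(S,\al,\be)$ presents $D^2\times I$. The tangle $T$ meets $S$ in points $z_1,\dots,z_\nu$, all lying in the deleted disks. The bottom and top of $D^2\times I$ are the disks $S_\alpha$ and $S_\beta$ obtained by compressing $S$ along $\al$ and $\be$.

The disk $D'$ cuts the complementary ball in $S^3$ into two products $S_\alpha\times I$ and $S_\beta\times I$, in which we may take $K_m$ to be vertical. Let $f_\alpha\colon S_\alpha\to D'$ and $f_\beta\colon S_\beta\to D'$ be the vertical projections, and put $z_j'=f_\alpha(z_j)$. We absorb the braid $b$ into $f_\beta$. We absorb the full twists into $f_\alpha$, as $m$ Dehn twists in a collar of $\partial D'$ in $D'$.

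Choose arcs in $S_\alpha$, with disjoint interiors missing the $z_j$: an arc $a_2$ from $z_2$ to $\partial S$, and an arc $a_j$ from $z_j$ to $z_2$ for each $j\geq3$. Choose disjoint arcs $b_j\subset S_\beta$ from $f_\beta^{-1}(z_j')$ to $\partial S$, for $j\neq2$, missing the other marked points. By choosing the images in $D'$ first, we arrange that outside the collar the arcs $f_\alpha(a_i)$ and $f_\beta(b_j)$ meet only at common endpoints. In the collar, $f_\alpha(a_2)$ spirals $m$ times and the $f_\beta(b_j)$ are radial.

In $S_\alpha$, each polygon forms a disk together with the compression disks along its sides. These disks and the remaining compression disks are pairwise disjoint, and they miss the $z_j$ and $\partial S$. The same is true in $S_\beta$. After isotopies of $f_\alpha$ and $f_\beta$, we may therefore assume that all the $a_j$ and $b_j$ lie in $S$ and miss the polygons.

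For each $j\geq2$, attach a tube to $\widehat S$ along the arc of $K_m$ from $z_j$ to $z_j'$ on the $\alpha$ side. Let $\alpha_j'$, for $j\geq2$, be the curve formed from $a_j$ and $f_\alpha(a_j)$ by passing through the tubes. Let $\beta_j'$, for $j\neq2$, be the boundary of a thin neighborhood of the arc $b_j\cup f_\beta(b_j)$. Take $z_1$ and $z_1'$ as basepoints. Together with $\al$ and $\be$, these data form a diagram $\D_m$.

\begin{lemma}
$\D_m$ is a doubly pointed Heegaard diagram for $(S^3,K_m)$, and the $P_v$ are regions of it.
\end{lemma}

\begin{proof}
Cut the $\alpha$ side along the disks of $\al$ and the rectangles $a_j\times I$. What remains is a ball containing the vertical arc from $z_1$ to $z_1'$. Before the tubes are added, the disks of $\be$ and of the $\beta_j'$ cut the $\beta$ side into $\nu$ balls, each containing one trivial arc. Since $K_m$ is connected, the $\nu-1$ solid tubes join these balls in a chain, giving a ball with one trivial arc. The new curves, tubes and basepoints miss the polygons.
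\end{proof}

The intersection points of $\D_m$ are of three kinds. There are points in $S$, which do not depend on $m$. There is one point $y_j\in\alpha_j'\cap\beta_j'$ near $z_j'$, for each $j\geq3$. Finally there are points in the collar, where $\alpha_2'$ meets each $\beta_j'$ twice per turn.

Join a fixed point of $S$ to each attaching curve by a path in $S$. For an intersection point $y$, consider the loop which goes out to $y$ along its $\alpha$ curve and returns along its $\beta$ curve. Let $\lambda(y)$ be its linking number with $K_m$. This is well defined because attaching curves have linking number zero. By~\eqref{alex}, two generators of $\wt\D_m$ have the same Alexander grading exactly when their sums of $\lambda\circ\pi$ agree. In the rest of this section $O(1)$ means bounded independently of $m$.

\begin{lemma}\label{weights}
After possibly changing the sign of $\lambda$, the following hold.
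\begin{enumerate}
\item Points of $S$ have $\lambda=O(1)$, and $\lambda(y_j)=m\nu+O(1)$ for $j\geq3$.
\item A point on the $r$th turn of the spiral, counted from its inner end, has $\lambda=(m-r)\nu+O(1)$.
\item Along the spiral from its inner end, the values of $\lambda$ at successive points of $\alpha_2'\cap\beta_1'$ decrease alternately by $1$ and by $\nu-1$, in some order.
\end{enumerate}
\end{lemma}

\begin{proof}
A loop in the Heegaard surface which misses the collar does not link $\partial D'$, since it misses a copy of $D'$ pushed to the $\beta$ side. So its linking number with $K_m$ is independent of $m$. This gives the claim for points of $S$.

One turn around the collar has linking number $\pm\nu$, and $\alpha_2'$ has linking number zero. So the loop obtained from $\alpha_2'$ by straightening the spiral has linking number $\mp m\nu$. The loop defining $\lambda(y_j)$ reaches $D'$ through a tube and returns radially across the collar. It therefore differs from the straightened loop by a class which misses the collar and does not depend on $m$. This gives (1). For a point on the $r$th turn, $r$ of the $m$ turns have been restored, which gives (2).

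Successive points of $\alpha_2'\cap\beta_1'$ are joined by a segment of the spiral and by an arc of $\beta_1'$ in $D'$. The resulting loops encircle, alternately, $z_1'$ alone and all the other $z_j'$, always in the direction of the spiral. This gives (3).
\end{proof}

Let $y_2$ be the innermost point of $\alpha_2'\cap\beta_1'$ in the collar, and put $\y=\{y_2,\dots,y_\nu\}$. Then $\x_0\cup\y$ is a generator of $\D_m$.

\begin{proof}[Proof of Theorem~\ref{realize}]
Take $K=K_m$ with $m$ large, and $i=A(\x_0\cup\y)$. The generator $\pi^{-1}(\x_0\cup\y)$ lies in $(\s_0,i)$, and its total weight is $n(\nu-1)m\nu+O(1)$. Let $\y'$ be any generator of $\wt\D_m$ in $(\s_0,i)$, so that it has the same total weight.

By Lemma~\ref{weights}, each of the $n(\nu-1)$ coordinates of $\y'$ over the curves $\alpha_j'$ has weight at most $m\nu+O(1)$. All its other coordinates have weight $O(1)$, as does any coordinate over $S$. Since $m$ is large, no coordinate over an $\alpha_j'$ lies over $S$. So $\y'$ contains every lift of $y_3,\dots,y_\nu$, and its $n$ coordinates over $\alpha_2'$ lie over the collar. These must lie over $\beta_1'$, because the lifts of the other $\beta_j'$ are occupied. The remaining coordinates form a generator $\x$ of $\wt\D_0$. Put $\delta=\epsilon(\pi^{-1}\x_0,\x)\in\mathcal E$.

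By Lemma~\ref{weights}(3), the weight of each collar coordinate falls short of $\lambda(y_2)$ by $0$, by $1$, or by at least $\nu-1$. The shortfall is $0$ only for a lift of $y_2$. Hence the total shortfall is at most $n$ or at least $\nu-1$. It must equal $|\xi_0(\pi_*\delta)|$. By~\eqref{gap}, it follows that $\pi_*\delta=0$ and that the shortfall is zero. Thus $\y'=\x\cup\pi^{-1}\y$.

The generators $\y'$ and $\pi^{-1}(\x_0\cup\y)$ have the same $\spinc$ structure and Alexander grading, so $\delta$ vanishes in $H_1(\Sigma_n(K)\setminus K)$. Then $\delta=0$, by~\eqref{factor} and Lemma~\ref{quotient}. By Lemma~\ref{class}, the generators in $(\s_0,i)$ are exactly the $\x_\sigma\cup\pi^{-1}\y$ with $\sigma$ independent in $\wt\Gamma$.

Now apply this to the total preimage of a generator of $\D_m$ in grading $i$. That generator must be $\x\cup\y$ with $n\,\epsilon(\x_0,\x)=0$ in the free abelian group $H_1(M_0)$. So the generators downstairs are exactly the $\x_\sigma\cup\y$ with $\sigma$ independent in $\Gamma$.

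It remains to find the differentials. The diagram $\D_m$ has no nonzero periodic domains, so it and $\wt\D_m$ are admissible. Let $D$ be a nonnegative domain in either diagram, from the generator of $\sigma$ to that of $\sigma'$. Then
\[
\Pi=D-\sum_{v\in\sigma}P_v+\sum_{v\in\sigma'}P_v
\]
is periodic. Downstairs $\Pi=0$. Upstairs $\pi_*\Pi=0$ and $\Pi$ is nonnegative off the polygons, so it vanishes off them. The free corners then show that $\Pi=0$ here too.

Thus $\sigma'\subset\sigma$, and $D$ is a union of $|\sigma\setminus\sigma'|$ disjoint embedded polygons. Each has Maslov index one and counts $\pm1$ (see~\cite[Section 9]{Ra}). Suppressing the fixed coordinates, we get
\[
\partial\x_\sigma=\sum_{v\in\sigma}\pm\,\x_{\sigma\setminus v}.
\]
By induction on $|\sigma|$, we may change the signs of the generators so that this is the simplicial boundary. Indeed, once this is done for smaller sets, $\partial\x_\sigma$ is a cycle on the boundary of a simplex with coefficients $\pm1$. The two summands are therefore the augmented chain complexes of $\Ind(\wt\Gamma)$ and $\Ind(\Gamma)$. Lemma~\ref{graph} finishes the proof.
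\end{proof}

\begin{proof}[Proof of Corollary~\ref{iff}]
If $n$ is a power of the characteristic, apply Corollary~\ref{rank}. Otherwise some prime $p$ dividing $n$ is invertible in $\Bbbk$. Let $X$ be the unit disk with $z$ identified with $e^{2\pi\sqrt{-1}/p}z$ for $|z|=1$. Let $\Z/n$ act through $\Z/p$ by rotations, and triangulate equivariantly. Then $\wt H_*(X;\Z)=\Z/p$, while $X^G$ is the disjoint union of a circle and a point. For the knot given by Theorem~\ref{realize}, the left side of the inequality is $0$ and the right side is $2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{torsion}]
Apply Theorem~\ref{realize} with $n=1$ to a wedge of spheres and Moore spaces.
\end{proof}

\begin{remark}
The knots $K_m$ are very large, and we control only one summand of their Floer homology. The other summands upstairs may well make up the deficit. It remains open whether $\dim\HFK(\Sigma_n(K),K;\Bbbk)\geq\dim\HFK(S^3,K;\Bbbk)$ for all $n$ and $\Bbbk$. By Corollary~\ref{iff}, such an inequality could not come from a spectral sequence which respects the splitting in Theorem~\ref{main}.
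\end{remark}

\appendix
\section{Polygons with one branch point}

\begin{lemma}\label{charts}
Let $P\subset S$ be an embedded bigon or triangle with convex corners, whose sides lie on attaching curves and whose interior contains exactly one branch point. Let $\wt P$ be its preimage in the $p$--fold cover. There is exactly one $J_0$--holomorphic polygon in $\Sym^p(\wt S)$ with domain $\wt P$, up to translation in the case of a bigon. For a bigon it is regular of index one. For a triangle its linearized operator is injective, with a cokernel of dimension $p-1$ having no nonzero $G$--invariant vector.
\end{lemma}

\begin{proof}
By the correspondence between maps to a symmetric product and branched covers~\cite[Lemma 3.6]{OS}, such a polygon is a proper holomorphic map $f$ of degree $p$ from the disk $\wt P$ to the strip or triangle, taking each corner to the vertex of its type. Identify source and target with the upper half-plane, putting the vertices at $0,\infty$ or at $0,1,\infty$. Then $f$ is a real rational function with prescribed simple zeros and poles, so it is unique up to a positive scalar. For a bigon the scalar is the translation. For a triangle it is fixed by the third vertex. The projection $\pi\colon\wt P\to P$, followed by a Riemann map, is a solution.

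Choose a holomorphic coordinate $x$ near $P$ which vanishes at the branch point, and a coordinate $y$ near $\wt P$ with $y^p=x$. Identify points of $\Sym^p$ with monic polynomials in $y$. Our solution, parametrized by $P$, is $u_0(x)=y^p-x$. A vector field along $u_0$ is a polynomial $\sum_{j<p}c_j(x)y^j$. It is holomorphic exactly when
\[
F(y)=\sum_{j<p}c_j(y^p)\,y^j
\]
is holomorphic on $\wt P$. This variation moves the root $y$ with velocity $-F(y)/py^{p-1}$, so it moves $\pi(y)=y^p$ with velocity $-F(y)$. The boundary condition says that $F\partial_x$ is tangent to the sides of $P$, and $F$ must decay at the corners.

Thus the linearized problem is the Riemann--Hilbert problem for $\pi^*E$ on $\wt P$. Here $E$ is the line bundle of vector fields on $P$ which are tangent to the boundary and vanish at the corners. If $P$ has $k$ corners, then $E$ has Maslov index $2-k$, and $\pi^*E$ has Maslov index $p(2-k)$. A line bundle of Maslov index $\mu$ on a disk gives an operator of index $1+\mu$, which is surjective if $\mu\geq-1$ and injective if $\mu\leq-1$.

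For $k=2$ the operator is therefore surjective of index one. For $k=3$ it is injective of index $1-p$. In that case its $G$--invariant part is the operator for $E$, which has Maslov index $-1$ and so is invertible.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} M.~Abouzaid, C.~Manolescu, \emph{Canonical orientations in Heegaard Floer theory}, arXiv:2510.20062.

\bibitem{BLM} E.~Bao, T.~Lawson, C.\,Y.~Mak, \emph{Localization of Lagrangian Floer homology for $\Z_p$--actions}, arXiv:2610.14468.

\bibitem{BP} T.~Bates, A.~Parikh, \emph{A note on the knot Floer homology of freely $2$--periodic knots and their quotients}, arXiv:2606.21834.

\bibitem{EVW} J.~Ellenberg, A.~Venkatesh, C.~Westerland, \emph{Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields}, Ann. of Math. 183 (2016).

\bibitem{FV} M.~Fried, H.~V\"olklein, \emph{The inverse Galois problem and rational points on moduli spaces}, Math. Ann. 290 (1991).

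\bibitem{GMS} J.~Gonz\'alez-Meneses, P.\,M.\,G.~Manch\'on, M.~Silvero, \emph{A geometric description of the extreme Khovanov cohomology}, Proc. Roy. Soc. Edinburgh Sect. A 148 (2018).

\bibitem{Gr} J.\,E.~Grigsby, \emph{Knot Floer homology in cyclic branched covers}, Algebr. Geom. Topol. 6 (2006).

\bibitem{He} K.~Hendricks, \emph{A rank inequality for the knot Floer homology of double branched covers}, Algebr. Geom. Topol. 12 (2012), 2127--2178.

\bibitem{HLL} K.~Hendricks, T.~Lidman, R.~Lipshitz, \emph{Rank inequalities for the Heegaard Floer homology of branched covers}, Doc. Math. 27 (2022), 581--612.

\bibitem{HLS} K.~Hendricks, R.~Lipshitz, S.~Sarkar, \emph{A flexible construction of equivariant Floer homology and applications}, J. Topol. 9 (2016).

\bibitem{JM} S.~Jabuka, T.~Mark, \emph{On the Heegaard Floer homology of a surface times a circle}, Adv. Math. 218 (2008).

\bibitem{Ju} A.~Juh\'asz, \emph{Holomorphic discs and sutured manifolds}, Algebr. Geom. Topol. 6 (2006).

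\bibitem{La} T.~Large, \emph{Equivariant Floer theory and double covers of three-manifolds}, arXiv:1910.12119.

\bibitem{Le} A.\,S.~Levine, \emph{Computing knot Floer homology in cyclic branched covers}, Algebr. Geom. Topol. 8 (2008); arXiv:0709.1427.

\bibitem{LM} T.~Lidman, C.~Manolescu, \emph{Floer homology and covering spaces}, Geom. Topol. 22 (2018), 2817--2838.

\bibitem{LT} R.~Lipshitz, D.~Treumann, \emph{Noncommutative Hodge-to-de Rham spectral sequence and the Heegaard Floer homology of double covers}, J. Eur. Math. Soc. 18 (2016).

\bibitem{OS} P.~Ozsv\'ath, Z.~Szab\'o, \emph{Holomorphic disks and topological invariants for closed three-manifolds}, Ann. of Math. 159 (2004).

\bibitem{OSknot} P.~Ozsv\'ath, Z.~Szab\'o, \emph{Holomorphic disks and knot invariants}, Adv. Math. 186 (2004).

\bibitem{Ra} J.~Rasmussen, \emph{Floer homology and knot complements}, PhD thesis, Harvard University (2003).

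\bibitem{Se08} P.~Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, European Mathematical Society (2008).

\bibitem{Se15} P.~Seidel, \emph{The equivariant pair-of-pants product in fixed point Floer cohomology}, Geom. Funct. Anal. 25 (2015).

\bibitem{SS} P.~Seidel, I.~Smith, \emph{Localization for involutions in Floer cohomology}, Geom. Funct. Anal. 20 (2010).

\bibitem{SZ} E.~Shelukhin, J.~Zhao, \emph{The $\Z/p\Z$--equivariant product-isomorphism in fixed point Floer cohomology}, J. Symplectic Geom. 19 (2021); arXiv:1905.03666.

\end{thebibliography}

\end{document}
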